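# The Dvoretzky covering problem for orbits, and in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly when shrinking intervals centred along a typical orbit of a mixing expanding Markov map cover a given set infinitely often. The Gibbs measure, the decreasing radii and the analytic target set are all arbitrary. The answer is a capacity criterion, and it is the same as for independent centres. In particular, Shepp's condition is necessary and sufficient for the sequence $2^nx \bmod 1$. We prove the same criterion in every dimension for hyperbolic toral automorphisms and expanding toral endomorphisms, for independent uniform translates of homothets of any convex body, and for homothets of a polytope whose independent centres have an arbitrary law.

## 1. Introduction

Let $X$ be $[0,1]$, $\mathbb R^d$ or $\mathbb T^d$. Fix a bounded open convex set $K\subset\mathbb R^d$ containing $0$. We call $B(y,r)=y+rK$ a *ball*, and set $B(y,r)=\emptyset$ for $r\le0$. Let $r_1\ge r_2\ge\dots>0$ tend to $0$. For a stationary sequence $(\xi_n)$ in $X$ with marginal law $\mu$, put
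$$\mathcal F=\{y\in X:\ \xi_n\in B(y,r_n)\text{ for only finitely many }n\}.$$
This is the complement of $\limsup_n(\xi_n-r_nK)$. A set $A$ is *covered* if $A\cap\mathcal F=\emptyset$.

The first question raised by Liao and Seuret [LS] is this: when $\xi_n=T^nx$ is an orbit, for which sequences $(r_n)$ is the whole interval covered? For independent uniform points on the circle, this is Dvoretzky's problem [D].

### Previous results

**Orbits.** For $r_n=n^{-\delta}$ and a Gibbs measure with largest local dimension $\alpha_+$, the critical exponent for covering is $\delta=1/\alpha_+$. This is due to Fan, Schmeling and Troubetzkoy [FST] for the doubling map and to [LS] for Markov maps. The case $\delta=1/\alpha_+$ is left open in [LS]. Related results on self-similar sets are in [BKT].

Hauke, Shubin, Stefanescu and Zafeiropoulos [HSSZ] proved that, for lacunary $(q_n)$ and Lebesgue almost every $x$, arcs of length $C/n$ centred at $q_nx$ cover the circle when $C$ is large and fail to do so when $C$ is small. For $q_n=2^n$ their explicit sufficient value is $C=16000$. To my knowledge, neither the sharp constant nor a criterion for general radii was known, even in that case.

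**Independent centres.** Shepp [Sh] proved that uniform arcs of lengths $\ell_n$ cover the circle if and only if
$$\sum_n n^{-2}\exp(\ell_1+\dots+\ell_n)=\infty. \tag{1}$$
Kahane [Ka] characterised the covered compact sets by a capacity, on the circle and for homothetic simplices in $\mathbb T^d$. He left balls and cubes open. Zhou [Z] recently settled the case of Euclidean balls with uniform centres and $A=\mathbb T^d$.

After work of Fan and Karagulyan [FK], Anttila and Myllyoja [AM] obtained a capacity criterion for every measure on $\mathbb R$. For measures on $\mathbb R^d$ they found the critical exponent for polynomial radii and left general radii open.

### The theorem

Define
$$W(y,y')=\sum_{n\ge1}\mu\big(B(y,r_n)\cap B(y',r_n)\big).$$
The *energy* of a probability measure $\nu$ is $\iint e^{W}\,d\nu\,d\nu$. A set has *positive capacity* if it carries a probability measure of finite energy, and *zero capacity* otherwise.

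We treat two dynamical cases, in which $\xi_n=T^nx$ and $x$ has law $\mu$, and two cases in which the $\xi_n$ are independent.

* **(D1)** $X=[0,1]$, $K=(-1,1)$, $T$ is a mixing expanding Markov map, and $\mu$ is the Gibbs measure of a potential that is Hölder on each partition interval.
* **(D2)** $X=\mathbb T^d$, $K$ is arbitrary, $\mu$ is Haar measure, and $T$ is a hyperbolic linear automorphism or an expanding linear endomorphism.
* **(I1)** $X=\mathbb T^d$, $K$ is arbitrary, and $\mu$ is Haar measure.
* **(I2)** $X=\mathbb R^d$, $K$ is a polytope, and $\mu$ is any Borel probability measure.

In (D1), finitely many *partition points*, including $0$ and $1$, cut $[0,1]$ into open intervals. On each of them $T$ is monotone and extends to a $C^2$ map of the closure that sends endpoints to partition points. Some iterate satisfies $\inf|(T^n)'|>1$. Mixing means that the transition matrix is primitive. It is also used in [LS], through the decay of correlations.

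**Theorem 1.** *In each of the four cases, let $A\subset X$ be analytic. If $A$ has zero capacity, it is almost surely covered. If $A$ has positive capacity, it is almost surely not covered.*

Thus, in (D1) and (D2), **a typical orbit covers a given set if and only if an independent sample from the invariant measure does.**

**Corollary 2.** *In (D2) and (I1), let $v_n$ be the volume of $r_nK$ and put*
$$\Phi(t)=\exp\sum_n (v_n^{1/d}-t)_+^d .$$
*An analytic set is almost surely covered if and only if it has zero capacity for the kernel $\Phi(|y-y'|)$. In particular, the shape of $K$ is irrelevant. The torus is almost surely covered if and only if*
$$\int_0^1\Phi(t)\,t^{d-1}\,dt=\infty.$$
*For $d=1$ this is condition (1). For $v_n=\kappa/n$ it holds exactly when $\kappa\ge1$.*

For example, for almost every $x$, every real $y$ satisfies $\|2^nx-y\|<1/(2n)$ infinitely often. The constant $1/2$ cannot be lowered.

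The next corollary shows that the endpoint question of [LS] can have either answer.

**Corollary 3.** *In (D1), let $r_n=\kappa n^{-1/\alpha_+}$.*

1. *The interval is almost surely covered if $\kappa$ is large. If the set of points where $\mu$ has local dimension $\alpha_+$ has Hausdorff dimension zero, this holds for every $\kappa>0$.*
2. *If $\mu$ is absolutely continuous with density $h$, so that $\alpha_+=1$, the interval is almost surely covered if and only if $2\kappa\operatorname{ess\,inf}h\ge1$.*

When the body and the measure are both arbitrary, we obtain the criterion only up to an arbitrarily small dilation.

**Corollary 4.** *Let the $\xi_n$ be independent with any law on $\mathbb R^d$, let $K$ be arbitrary, and let $A$ be analytic. If $A$ has zero capacity for $(r_n)$, it is almost surely covered with radii $\kappa r_n$ for every $\kappa>1$. Otherwise it is almost surely not covered with radii $\kappa r_n$ for every $\kappa<1$.*

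### Method

We cut the orbit into long, almost independent blocks. Splitting the set covered by one block into independent boxes can only make covering harder. For random boxes, a multiparameter maximal inequality gives the capacity bound (Section 2).

The remaining difficulty is dependence inside a block. Visits cluster near periodic points, and a visit near $y$ forces a later visit near $T^jy$. An exact criterion cannot afford to lose a constant factor in $W$. Section 4 shows that both effects are negligible for measures of finite energy, although Gibbs measures need not be doubling. Sections 5 and 6 prove the two halves of Theorem 1.

Constants $c,C>0$ may change from line to line, and $|y-y'|$ denotes Euclidean distance.

## 2. Three elementary lemmas

Let $Y$ be a finite set. A *scheme* is a family of numbers $\lambda_S\ge0$ indexed by the nonempty sets $S\subset Y$. Each $S$ is chosen a Poisson number of times, with mean $\lambda_S$, independently. Let $u(\lambda)$ be the probability that the chosen sets do not cover $Y$, and put
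$$W_\lambda(y,y')=\sum_{S\ni y,y'}\lambda_S.$$

To *split* $S$ along a partition $S_1,\dots,S_q$ means to add $\lambda_S$ to each $\lambda_{S_i}$ and remove the original mass at $S$. The next lemma is a simple form of positive association, a principle also used in [Z].

**Lemma 5.** *Splitting does not decrease $u(\lambda)$.*

*Proof.* It suffices to treat two pieces. Put $p=1-e^{-\lambda_S}$. Condition on all choices that do not come from the mass being moved, and let $U$ be the set they leave uncovered. If $U=\emptyset$ or $U\not\subset S$, splitting changes nothing. Otherwise $U$ is covered with probability $p$ before splitting, and with probability $p$ or $p^2$ afterwards. ∎

A *box* in $\mathbb R^D$ is a product of intervals, bounded or not. The next proof uses Cairoli's iteration of Doob's inequality [Ca], as in the potential theory of multiparameter Markov processes [FS, Kh]. For dyadic cubes the statement is, up to the constant, Lyons's bound for tree percolation [Ly].

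**Lemma 6.** *Let $Y\subset\mathbb R^D$, and suppose that every $S$ with $\lambda_S>0$ is the intersection of $Y$ with a box. Then some probability measure $\nu$ on $Y$ satisfies*
$$\iint e^{W_\lambda}\,d\nu\,d\nu\le 16^D/u(\lambda).$$

*Proof.* Let $\nu$ minimise the left side, and let $I$ be the minimum. Varying $\nu$ towards a point mass gives
$$\sum_{y'}e^{W_\lambda(y,y')}\nu(y')\ge I\qquad\text{for every }y\in Y.$$
Put
$$Z=\sum_{y'}\nu(y')\,e^{W_\lambda(y',y')}\,\mathbf 1\{y'\text{ is uncovered}\}.$$
Then $\mathbb EZ^2=I$.

For $\sigma\in\{\pm1\}^D$, write $y\le_\sigma y'$ if $\sigma_iy_i\le\sigma_iy_i'$ for all $i$. Let $\mathcal G_y^\sigma$ be generated by the Poisson variables of those $S$ for which
$$\min_{z\in S}\sigma_iz_i\le\sigma_iy_i\qquad(1\le i\le D). \tag{2}$$
Each of these $D$ conditions defines a one-parameter filtration. By independence, conditional expectation on $\mathcal G^\sigma_y$ is the composition of the $D$ corresponding conditional expectations. Applying Doob's $L^2$ inequality $D$ times shows that $Z_\sigma=\max_y\mathbb E[Z\mid\mathcal G_y^\sigma]$ satisfies $\|Z_\sigma\|_2\le2^D\sqrt I$.

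Suppose $y\le_\sigma y'$, $y'\in S$ and $\lambda_S>0$. Since $S$ comes from a box, (2) holds if and only if $y\in S$. Hence, on the event that $y$ is uncovered,
$$\mathbb E[Z\mid\mathcal G^\sigma_y]\ge\sum_{y'\ge_\sigma y}e^{W_\lambda(y,y')}\nu(y').$$
Summing over $\sigma$, we get $\sum_\sigma Z_\sigma\ge I$ whenever some point is uncovered. Chebyshev's inequality gives $u(\lambda)\le16^D/I$. ∎

Identify $\mathbb T^d$ with $[0,1)^d$. Let $\tau(y,y')$ be the infimum of $\sqrt d\,2^{-i}$ over the generations $i\ge0$ at which $y,y'$ lie in the same half-open dyadic cube. Then $\tau(y,y')\ge|y-y'|$. The following comparison is standard; see [PP].

**Lemma 7.** *For each $\kappa>0$ there is $C$ such that, for every probability measure $\nu$ on $\mathbb T^d$ and every nonincreasing $g\ge0$,*
$$\iint g(\kappa|y-y'|)\,d\nu\,d\nu+\int_0^1g(t)t^{d-1}dt\le C\iint g(\tau)\,d\nu\,d\nu .$$

*Proof.* By taking mixtures and monotone limits, it suffices to treat $g=\mathbf 1_{[0,t]}$ with $t>0$. Let $i\geq 0$ be least with $\sqrt d\,2^{-i}\le t$. The integral on the right is $\sum_Q\nu(Q)^2$, summed over generation $i$. This is at least $2^{-id}\ge c\min(t,1)^d$, which bounds the second term. Each such cube is within distance $t/\kappa$ of at most $C$ others. The inequality $2\nu(Q)\nu(Q')\le\nu(Q)^2+\nu(Q')^2$ now bounds the first term. ∎

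## 3. Preliminaries

### 3.1 Normalisation and measurability

Rescale $K$ and the radii so that $K$ contains the open Euclidean unit ball and lies in the Euclidean ball of radius $R$ about $0$. By convexity,
$$|y-y'|\le\delta\quad\Longrightarrow\quad B(y',r-\delta)\subset B(y,r). \tag{3}$$

Changing finitely many radii affects neither $\mathcal F$ nor the finiteness of energies. So on the torus we assume $r_1\le1/(4R)$. There, for $s\le r_1$ and $t=|y-y'|$,
$$|K|(s-t)_+^d\le\mu\big(B(y,s)\cap B(y',s)\big)\le|K|\Big(s-\frac t{2Rd}\Big)_+^d . \tag{4}$$
The lower bound follows from (3). For the upper bound, a chord of $B(y,s)$ parallel to $y-y'$ has length $\ell\le2Rs$. Its part in the intersection has length $(\ell-t)_+\le\ell(1-t/(2Rs))_+$. Integrate over the chords and use $(1-x)_+\le(1-x/d)_+^d$.

For analytic $A$, the event $\{A\cap\mathcal F\ne\emptyset\}$ is analytic, hence measurable after completion. Shifting the sequence $(\xi_n)$ can only shrink $\mathcal F$, because the radii decrease. By ergodicity, the event has probability $0$ or $1$. In the second case we say that $A$ is *hit*.

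Every analytic set that is hit has a compact subset that is hit. Indeed, as in [AM], the Jankov–von Neumann theorem [Ke, 18.1] selects a point of $A\cap\mathcal F$ in a universally measurable way. The law of this point gives positive mass to some compact subset of $A$.

It remains to prove that $A$ is hit if and only if it has positive capacity.

### 3.2 Properties of the dynamics

A *standard set* means an interval in (D1), and a ball of radius at most $r_1$ in (D2).

**Lemma 8.** *In (D1) and (D2) there are $\theta\in(0,1)$, $\alpha>0$ and $C$ with the following properties.*

**(a)** *There is a stationary finite-valued process $(\omega_i)_{i\in\mathbb Z}$ such that*
$$|\mathbb P(\mathcal E\cap \mathcal E')-\mathbb P(\mathcal E)\mathbb P(\mathcal E')|\le C\theta^g\,\mathbb P(\mathcal E)\mathbb P(\mathcal E')$$
*whenever $g\ge1$, $\mathcal E$ depends on $(\omega_i)_{i\le n}$, and $\mathcal E'$ depends on $(\omega_i)_{i\ge n+g}$. For each $k$, the point $\xi_n$ lies within $\delta_k:=C\theta^k$ of a fixed function $\xi_n^{(k)}$ of $(\omega_{n-k},\dots,\omega_{n+k})$.*

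**(b)** *The $\delta$-neighbourhood of the boundary of a standard set has measure at most $C\delta^\alpha$. So does $B(y,r+\delta)\setminus B(y,r-\delta)$ for $r\le r_1$.*

**(c)** *For $j\ge1$ and standard sets $E,E'$, of equal radius in (D2),*
$$\mu(E\cap T^{-j}E')\le C\big(\theta^j+\mu(E)^{1/d}\big)\mu(E').$$

**(d)** *For all large $j$ there is a set $P_j$ of at most $C^j$ points such that $\operatorname{dist}(z,P_j)\le C|T^jz-z|$ for all $z\in X$.*

**(e)** *In (D1), $\mu(B(q,2r))\le C^j\mu(B(q,r))$ for all $q\in P_j$ and $r>0$.*

*Proof in (D1).* We regard cylinders as open intervals and $\mu$ as a measure on $\mathbb R$. We use bounded distortion and the following standard facts about Gibbs measures [Bo, Chapter 1]. The itinerary process has the mixing property in (a). The length and the measure of a $j$-cylinder $I$ both lie between $c^j$ and $C\theta^j$. Finally,
$$\mu(E)\asymp\mu(I)\,\mu(T^jE)\qquad\text{for Borel }E\subset I. \tag{5}$$
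In particular, $c|J|^\beta\le\mu(J)\le C|J|^\alpha$ for all intervals $J\subset[0,1]$ and some $\alpha,\beta>0$. This gives (a) and (b).

Let $E^\circ$ be the union of the $j$-cylinders contained in an interval $E$, and put $E^\partial=E\setminus E^\circ$. Up to a null set, $E^\partial$ lies in two $j$-cylinders. By (5), for every Borel set $E'$,
$$\mu(E^\circ\cap T^{-j}E')\le C\mu(E)\mu(E'),\qquad \mu(E^\partial\cap T^{-j}E')\le C\theta^j\mu(E'). \tag{6}$$
This proves (c).

Take $j$ so large that $|(T^j)'|\ge2$. Let $P_j$ consist of the endpoints of the $j$-cylinders and the fixed points of $T^j$ inside them. On each cylinder, $T^jz-z$ is monotone with slope at least $1$ in absolute value. So within distance $|T^jz-z|$ of $z$ there is a zero of this function or an endpoint. This proves (d).

For (e), note that the continuously extended branches of $T$ map $P_j$ into itself. We claim that each $q\in P_j$ is at distance at least $c^j$ from each partition point $p\ne q$. This is clear if $q$ is a cylinder endpoint. Otherwise, let $n_*$ be the number of partition points, and suppose that the interval between $p$ and $q$ lies in one $(n_*j)$-cylinder. Its images under $T^{ij}$, $0\le i\le n_*$, have strictly increasing lengths, and each joins $q$ to a partition point. This is impossible. Hence the interval contains a whole $(n_*j)$-cylinder adjacent to $p$, and the claim follows.

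We now prove (e) on the right of $q$; the left is symmetric. We may assume $q+r<1$. Put $J'=(q,q+r)$ and $J=(q,\min(q+2r,1))$. Let $n\ge0$ be maximal such that $J$ lies in an $n$-cylinder. Then $T^nJ$ contains a partition point and has an endpoint in $P_j$, so $|T^nJ|\ge c^j$. Bounded distortion gives $|T^nJ'|\ge c|T^nJ|$. By (5),
$$\mu(J')/\mu(J)\ge c\,\mu(T^nJ')\ge C^{-j}.$$

*Proof in (D2).* For an automorphism, (a) follows from coding by a Markov partition [Bo]. For an expanding matrix, take the $\omega_i$ independent and uniform on representatives of $\mathbb Z^d/T\mathbb Z^d$. The point $x=\sum_{i\ge1}T^{-i}\omega_i$ is Haar distributed, since its nontrivial Fourier coefficients vanish. This gives (a). Property (b) holds with $\alpha=1$.

For (c), let $r$ be the common radius. Choose a unit vector $v$ with $b:=|T^jv|\ge\theta^{-j}$. A chord of $E$ parallel to $v$ is mapped to a segment of length at most $2Rrb$. This segment meets at most $C(1+rb)$ integer translates of $E'$, each in length at most $2Rr$. So the chord meets $T^{-j}E'$ in length at most $Cr(b^{-1}+r)$. Integrating over the chords proves (c).

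Finally, let $P_j$ be the set of fixed points of $T^j$. It has $|\det(T^j-I)|\le C^j$ elements. Hyperbolicity gives $\sup_j\|(T^j-I)^{-1}\|<\infty$, and (d) follows. ∎

In the independent cases we put $\delta_k=0$ and $\xi_n^{(k)}=\xi_n$.

### 3.3 Removing points that are visited too often

Fix an integer $a\ge10d$, and set
$$N_k=k^a,\qquad M_k=N_{k+1}-N_k,\qquad \rho_k=r_{N_k},\qquad B_k(y)=B(y,\rho_k).$$
For $m\ge1$, define the closed set
$$\Theta_m=\{y\in X:\ M_k\,\mu(B_k(y))\le m\,k^{-1/2}\text{ for all }k\ge1\}.$$

**Lemma 9.** *Every measure of finite energy is carried by $\bigcup_m\Theta_m$. Almost surely, $\mathcal F\subset\bigcup_m\Theta_m$.*

*Proof.* For each $k$ we partition $X$ into at most $Ck^C$ Borel cells $\Delta$, and choose sets $J_\Delta$ such that
$$J_\Delta\subset B_k(y),\qquad\mu(J_\Delta)\ge\mu(B_k(y))-1/N_k\qquad(y\in\Delta).$$
On the torus, take cubes of side comparable to a small multiple of $1/N_k$, and slightly shrunken balls. In the other cases, write $K=\{z:\ell_i(z)<1,\ 1\le i\le D\}$ with linear forms $\ell_i$. Partition $X$ according to the integer parts of the $D$ numbers
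$$DN_k\,\mu\{z:\ell_i(z)<\ell_i(y)+\rho_k\},$$
and take $J_\Delta=\bigcap_{y\in\Delta}B_k(y)$. In the dynamical cases, $J_\Delta$ is a standard set.

Call a cell *heavy* if it contains a point $y$ with $M_k\mu(B_k(y))>k^{-1/2}$. For large $k$, a heavy cell has $N_k\mu(J_\Delta)\ge c\sqrt k$. Every point outside $\bigcup_m\Theta_m$ lies in a heavy cell for infinitely many $k$.

If $\Delta$ is heavy, then $W\ge c\sqrt k$ on $\Delta\times\Delta$. So a measure $\nu$ of finite energy has $\nu(\Delta)\le Ce^{-c\sqrt k}$. The Borel–Cantelli lemma proves the first assertion.

Next, for heavy $\Delta$, the probability that $\xi_n\notin J_\Delta$ for all $n\in[N_k/2,N_k]$ is at most $C\exp(-ck^{1/4})$. This is immediate for independent points. For orbits, put $g=\lceil k^{1/4}\rceil$ and use times spaced $3g$ apart. At each such time, consider the event that $\xi_n^{(g)}$ is at distance more than $\delta_g$ from the complement of $J_\Delta$. It implies $\xi_n\in J_\Delta$. By Lemma 8(b), it has probability at least $\mu(J_\Delta)/2$ for large $k$. By Lemma 8(a), all these events fail with probability at most
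$$(1+C\theta^g)^{N_k}\exp\big(-cN_k\mu(J_\Delta)/g\big)\le C\exp(-ck^{1/4}).$$
By Borel–Cantelli, almost surely for all large $k$, every heavy $J_\Delta$ is visited during $[N_k/2,N_k]$. This proves the second assertion. ∎

From now on, constants may depend on $m$. For $y\in\Theta_m$,
$$\sum_k k^{-1}M_k\,\mu(B_k(y))\le C,\qquad \mu(B_k(y))^{1/d}\le Ck^{-9}. \tag{7}$$
Define
$$w(y,y')=\sum_kM_k\,\mu\big(B_k(y)\cap B_k(y')\big).$$
Since the radii decrease, $W$ lies between $w$ and the same sum with $M_{k-1}$ in place of $M_k$. As $M_{k-1}=M_k(1+O(1/k))$, (7) gives
$$w-C\le W\le w\qquad\text{on }\Theta_m\times\Theta_m. \tag{8}$$

### 3.4 Blocks

In Section 5, *stage $k$* is the time interval $(N_{k-1},N_k]$, on which $r_n\ge\rho_k$. In Section 6 it is $[N_k,N_{k+1})$, on which $r_n\le\rho_k$.

In the dynamical cases, for large $k$, cut stage $k$ into as many *blocks* of length $L_k=k^2$ as possible, each followed by a *gap* of length $3k$. The last gap absorbs the remainder. In the independent cases, take $L_k=1$ and no gaps. The number $b_k$ of blocks satisfies
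$$M_k(1-C/k)\le b_kL_k\le M_k.$$
Write
$$h_k(E)=\mathbb P(\xi_i\in E\text{ for some }1\le i\le L_k).$$

To a block or gap $J$ of stage $k$, attach the vector $(\xi_n^{(k)})_{n\in J}$. Since $\sum_kb_k\theta^k<\infty$, repeated use of Lemma 8(a) gives the following for all large $k_0$, uniformly in $l$.

**(Q)** *The joint law of the vectors attached to the blocks of stages $k_0,\dots,l$ lies between $1/2$ and $2$ times the product of their laws. The same holds if we add one gap and delete the blocks adjacent to it.*

## 4. Short returns are negligible

This section concerns (D1) and (D2). The dependence inside blocks is measured by
$$V(y,y')=\sum_kM_k\sum_{1\le j<L_k}\mu\big(B_k(y)\cap T^{-j}B_k(y')\big).$$

**Proposition 10.** *Let $0<\gamma\le1$, and let $\nu$ be a probability measure on $\Theta_m$ with $\iint e^{\gamma w}d\nu\,d\nu<\infty$. There is a Borel set $A'\subset\Theta_m$ with $\nu(A')>0$ such that $V(y,y)$ is bounded on $A'$ and*
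$$\iint_{A'\times A'}\exp\big(\gamma w(y,y')+V(y,y')+V(y',y)\big)\,d\nu\,d\nu<\infty .$$

*Proof.* Constants may depend on $\nu$ and $\gamma$. We repeatedly use the following consequence of the hypothesis:
$$w\ge s\text{ on }E\times E\quad\Longrightarrow\quad\nu(E)\le Ce^{-cs}. \tag{9}$$

**Step 1: a dichotomy.** Let $S_j(y,y')$ be the set of $k$ such that $B_k(y)\cap T^{-j}B_k(y')\neq\emptyset$. Define
$$V_j(y,y')=\begin{cases}\displaystyle\sum_kM_k\,\mu\big(B_k(y)^\partial\cap T^{-j}B_k(y')\big)&\text{in (D1)},\\[2mm] \displaystyle C\theta^j\sum_{k\in S_j(y,y')}M_k\,\mu(B_k(y'))&\text{in (D2)}.\end{cases}$$
Here $\partial$ refers to $j$-cylinders, and $C$ is the constant of Lemma 8(c). That lemma, (6) and (7) give, in both cases and for $y,y'\in\Theta_m$,
$$V\le C+\sum_{j\ge1}V_j,\qquad V_j(y,y')\le C\theta^j\sum_{k\in S_j(y,y')}M_k\,\mu(B_k(y')). \tag{10}$$

Let $j$ be large and put $t=|y-y'|$. If $k\in S_j(y,y')$, some $z\in B_k(y)$ satisfies $|T^jz-z|\le t+2R\rho_k$. By Lemma 8(d),
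$$\operatorname{dist}(y',P_j)\le C_1\max(t,\rho_k)$$
for a fixed $C_1\ge1$. Put $C_0=2RC_1$ and
$$\Gamma_j(y)=\sum_{k:\ \operatorname{dist}(y,P_j)\le C_0\rho_k}M_k\,\mu(B_k(y)).$$
We claim that
$$V_j(y,y')\le C\theta^j\,\Gamma_j(y')\qquad\text{or}\qquad w(y,y')\le\Gamma_j(y'). \tag{11}$$
The first alternative holds if $\rho_k\ge t$ for all $k\in S_j(y,y')$. In particular, it holds when $y=y'$. Otherwise $\operatorname{dist}(y',P_j)\le C_1t$. Every $k$ contributing to $w(y,y')$ has $t\le2R\rho_k$, so the second alternative holds.

In Steps 2–4 we prove, for large $j$,
$$\nu\{\Gamma_j>j^2\}\le C^je^{-cj^2}, \tag{12}$$
$$(\nu\times\nu)\{V_j>u\}\le C^j\exp(-c\,\theta^{-j}u)\qquad(u\ge j^{-2}). \tag{13}$$

**Step 2: (12) and (13) in (D2).** For $p\in\mathbb T^d$, $b\ge1$ and $s>0$, we have
$$\nu\Big\{y:\sum_{k:\,|y-p|\le b\rho_k}M_k|K|\rho_k^d>s\Big\}\le Cb^de^{-cs}.$$
To see this, let $l$ be least with $\sum_{k\le l}M_k|K|\rho_k^d>s$. If there is no such $l$, the set is empty. Otherwise it lies within distance $b\rho_l$ of $p$. Cover it by $Cb^d$ sets of diameter at most $\rho_l/2$. By (4), $w\ge2^{-d}s$ on the square of each, so (9) applies.

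Summing over $p\in P_j$ with $b=C_0$ gives (12). If $k\in S_j(y,y')$, then $|y'-T^jy|\le C^j\rho_k$. Fixing $y$ and taking $p=T^jy$ and $b=C^j$ gives (13).

**Step 3: (12) in (D1).** Give $\Omega=\mathbb N\times[0,1]$ the measure $\Lambda$ that equals $M_k\mu$ on the $k$-th copy of $[0,1]$. For real $y$, put
$$H_y=\{(k,z)\in\Omega:|z-y|<\rho_k\}.$$
Then $w(y,y')=\Lambda(H_y\cap H_{y'})$. For every Borel set $G\subset\Omega$ of finite measure,
$$\nu\{y:\Lambda(G\cap H_y)>s\}\le C(1+\Lambda(G))e^{-cs}. \tag{14}$$
Indeed, the nondecreasing function
$$\psi(y)=\Lambda\{(k,z)\in G:z-\rho_k<y\}+\Lambda\{(k,z)\in G:z+\rho_k\le y\}$$
takes values in $[0,2\Lambda(G)]$, and $\Lambda(G\cap(H_y\triangle H_{y'}))\le|\psi(y)-\psi(y')|$. Two points of the set in (14) with the same value of $\lfloor\psi\rfloor$ therefore have $w\ge s-1$. Now apply (9).

Also, for every real $p$,
$$\nu\{y:w(y,p)>s\}\le Ce^{-cs}. \tag{15}$$
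This follows from (9), since $w(y,y')\ge\min(w(y,p),w(y',p))$ when $y,y'$ are on the same side of $p$.

Fix $q\in P_j$ and $s=j^2$, and consider
$$\Gamma^q(y)=\sum_{k:\,|y-q|\le C_0\rho_k}M_k\,\mu(B_k(y)).$$
Let $l$ be least with $\sum_{k\le l}M_k\mu(B(q,\rho_k/2))>s$, with $l=\infty$ if there is none. The terms of $\Gamma^q(y)$ with $k<l$ sum to at most $\Lambda(G\cap H_y)$, where
$$G=\{(k,z):k<l,\ |z-q|<(C_0+1)\rho_k\}.$$
By Lemma 8(e), $\Lambda(G)\le C^js$. So (14) controls these terms.

Suppose now that $l<\infty$. Any two points within $\rho_l/2$ of $q$ have $w>s$. Hence these points form a set of $\nu$-measure at most $Ce^{-cs}$. For any other $y$, a term with $k\ge l$ can occur only if
$$\rho_l/2<|y-q|\le C_0\rho_k\le C_0\rho_l.$$
Take a grid of mesh $\rho_l/(2C_0)$ spanning $[q-C_0\rho_l,q+C_0\rho_l]$. It has boundedly many points. If $p_-\le y\le p_+$ are neighbouring grid points, then $B_k(y)\subset B_k(p_-)\cup B_k(p_+)$ for each such term. These terms therefore sum to at most $w(y,p_-)+w(y,p_+)$, which (15) controls.

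Altogether, $\nu\{\Gamma^q>s\}\le C^j(1+s)e^{-cs}$. Since $\Gamma_j=\max_{q\in P_j}\Gamma^q$, (12) follows.

**Step 4: (13) in (D1).** We use a level-set argument suggested by the analysis of two independent learners in [AHLZ]. For $\zeta\in\Omega$, put $f(\zeta)=\nu\{y:\zeta\in H_y\}$. Then
$$\int f^2d\Lambda=\iint w\,d\nu\,d\nu<\infty.$$
So for $0<\varepsilon\le1$, the set $G_\varepsilon=\{f>\varepsilon\}$ has finite measure. Integrating (14) gives
$$\varepsilon\Lambda(G_\varepsilon)\le\int\Lambda(G_\varepsilon\cap H_y)\,d\nu(y)\le C\log(2+\Lambda(G_\varepsilon)).$$
Consequently
$$\Lambda(G_\varepsilon)\le C\varepsilon^{-3/2},\qquad \int_{\{f\le\varepsilon\}}f^2d\Lambda\le\int_0^\varepsilon2s\,\Lambda(G_s)\,ds\le C\varepsilon^{1/2}.$$

Let $T$ act on the second coordinate of $\Omega$. It preserves $\Lambda$, and (5) gives $\Lambda(T^jG_\varepsilon)\le C^j\varepsilon^{-3/2}$. Split the set measured by $V_j$ into its parts inside and outside $G_\varepsilon$. The second inequality in (6) yields
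$$V_j(y,y')\le C\theta^j\Lambda(T^jG_\varepsilon\cap H_{y'})+\Lambda\big((H_y\setminus G_\varepsilon)\cap T^{-j}H_{y'}\big).$$
By Cauchy–Schwarz, the mean of the last term under $\nu\times\nu$ is
$$\int_{\{f\le\varepsilon\}}f\cdot(f\circ T^j)\,d\Lambda\le C\varepsilon^{1/4}.$$
Apply (14) to the first term and Markov's inequality to the second. For some $c_1>0$,
$$(\nu\times\nu)\{V_j>u\}\le C^j\varepsilon^{-3/2}e^{-c_1\theta^{-j}u}+C\varepsilon^{1/4}/u .$$
The choice $\varepsilon=\exp(-c_1\theta^{-j}u/3)$ proves (13).

**Step 5: conclusion.** If $\nu$ has an atom $y$, then $w(y,y)<\infty$. By (10), $V(y,y)<\infty$, and we take $A'=\{y\}$. So assume that $\nu$ has no atoms.

Fix a large $j_0$. By (12), the set
$$A_0=\{y\in\Theta_m:\Gamma_j(y)\le j^2\text{ for all }j\ge j_0\}$$
has positive measure. The support of $\nu|_{A_0}$ is uncountable. It therefore contains a nonperiodic point $y_0$ at which all iterates of $T$ are continuous. Some neighbourhood $U$ of $y_0$ satisfies $U\cap T^{-j}U=\emptyset$ for $1\le j<j_0$.

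Let $A'$ be the intersection of $A_0$ with a sufficiently small neighbourhood of $y_0$. For $y,y'\in A'$ and $j<j_0$, the sets $S_j(y,y')$ lie in one fixed finite set. So these $V_j$ are bounded on $A'\times A'$. By (10) and the first alternative in (11), $V(y,y)$ is bounded on $A'$.

On $A'\times A'$, put
$$\Xi=\sup_{j\ge j_0}\ j^2\max\big(V_j(y,y'),V_j(y',y)\big).$$
Then $V(y,y')+V(y',y)\le C+4\Xi$, and $\Xi<\infty$ almost everywhere by (13). The required integral over $\{\Xi\le1\}$ is finite by hypothesis.

Suppose that $i<\Xi\le i+1$ for an integer $i\ge1$. Then for some $j\ge j_0$, one of $V_j(y,y')$ and $V_j(y',y)$ exceeds $i/j^2$. If $j_0$ is large, this exceeds $C\theta^jj^2$, so (11) forces $w(y,y')\le j^2$. By (13), the integral over $\{\Xi>1\}$ is at most
$$C\sum_{i\ge1}\sum_{j\ge j_0}C^j\exp\big(j^2+4i-c\,\theta^{-j}i/j^2\big).$$
This is finite for large $j_0$, because the constants in (13) do not depend on $j_0$. ∎

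## 5. A set that is hit has positive capacity

Let $0<\gamma\le1$. Say that $A\subset\Theta_m$ satisfies $(\mathrm H_\gamma)$ if there is $C$ such that
$$\sum_k\frac{M_k}{L_k}\,h_k(E_k)\ge\gamma\sum_kM_k\,\mu(E_k)-C$$
for every $y\in A$ and every finite sequence of sets $E_k\subset B_k(y)$. In the dynamical cases, the $E_k$ are required to be standard or empty. In the independent cases they are any Borel sets, and $(\mathrm H_1)$ is automatic.

**Proposition 11.** *If a compact set $A\subset\Theta_m$ is hit and satisfies $(\mathrm H_\gamma)$, then it carries a probability measure $\nu$ with $\iint e^{\gamma w}d\nu\,d\nu<\infty$.*

*Proof.* Fix $k_0$ large. With probability at least $1/2$, some $y\in A$ satisfies $\xi_n\notin B_k(y)$ for every $k\ge k_0$ and every $n$ in stage $k$.

Let $l>k_0$, let $Y$ be a finite $(1/l)$-dense subset of $A$, and put
$$s_k=\rho_k-1/l-2\delta_k.$$
In this proof, sums over $k$ run from $k_0$ to $l$, and constants do not depend on $l$.

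*Reduction to a scheme.* By (3), with probability at least $1/2$, some $y\in Y$ satisfies $\xi_n^{(k)}\notin B(y,s_k+\delta_k)$ throughout the blocks of stages $k_0,\dots,l$.

Replace the blocks by independent copies. Say that a block of stage $k$ *covers* $y$ if one of its points lies in $B(y,s_k)$. By (Q) and (3), the independent blocks fail to cover $Y$ with probability at least $1/4$.

Now use a Poisson number of independent blocks at stage $k$, with mean $\beta_k=(1-1/k)b_k$. By Chebyshev's inequality, this number exceeds $b_k$ with probability at most $k^2/b_k$. These probabilities sum to less than $1/8$ if $k_0$ is large. The subsets of $Y$ covered by the individual blocks therefore form a scheme that fails to cover $Y$ with probability at least $1/8$.

By (7), $(\mathrm H_\gamma)$ remains true with $\beta_k$ in place of $M_k/L_k$. We claim that some probability measure $\nu_l$ on $Y$ satisfies
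$$\iint\exp\Big(\gamma\sum_kM_k\,\mu\big(B(y,s_k)\cap B(y',s_k)\big)\Big)\,d\nu_l\,d\nu_l\le C. \tag{16}$$

*Case (I2).* Write $K=\{z:\ell_i(z)<1,\ 1\le i\le D\}$. A point $\xi$ covers those $y$ with $\ell_i(y)>\ell_i(\xi)-s_k$ for all $i$. Under the injective map $y\mapsto(\ell_i(y))_{i\le D}$, this condition describes a box. Lemma 6 and $(\mathrm H_\gamma)$ give (16).

*Case (D1).* Split each subset of $Y$ into its maximal runs of consecutive points of $Y$. Let $\lambda$ be the resulting scheme. If a block has a point in $B(y,s_k)\cap B(y',s_k)$, it covers every point between $y$ and $y'$. So
$$W_\lambda(y,y')\ge\sum_k\beta_k\,h_k\big(B(y,s_k)\cap B(y',s_k)\big).$$
Lemmas 5 and 6, together with $(\mathrm H_\gamma)$, give (16).

*Cases (D2) and (I1).* Split each $S\subset Y$ into its maximal subsets of the form $Y\cap Q$, where $Q$ is a dyadic cube. Let $\lambda$ be the resulting scheme. By (3), if a block has a point in $B(y,s_k-\tau(y,y'))$, then $y$ and $y'$ lie in the same piece of the set it covers. Hence $(\mathrm H_\gamma)$ gives $e^{W_\lambda}\ge c\,g(\tau)$, where
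$$g(t)=\exp\Big(\gamma\sum_kM_k|K|(s_k-t)_+^d\Big).$$
Lemmas 5 and 6 give a measure $\nu_l$ with $\iint g(\tau)\,d\nu_l\,d\nu_l\le C$. By (4), the integrand in (16) is at most $g(|y-y'|/(2Rd))$. Lemma 7 now gives (16).

*Passing to the limit.* We may replace $s_k$ by $\rho_k-1/l$ in (16). In the dynamical cases this follows from Lemma 8(b) and $\sum_kM_k\delta_k^\alpha\le C$; in the other cases the two radii are equal.

The resulting integrands are lower semicontinuous, since balls are open. They increase with $l$ to a function that is at least $c\,e^{\gamma w}$. Let $\nu$ be a weak limit point of $(\nu_l)$; it is carried by $A$. Each fixed integrand has integral at most $C$ under $\nu\times\nu$. Monotone convergence finishes the proof. ∎

Now let $A$ be an analytic set that is hit. By Lemma 9, $A\cap\Theta_m$ is hit for some $m$. In the independent cases, apply Proposition 11 with $\gamma=1$ to a compact subset that is hit. By (8), $A$ has positive capacity.

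In the dynamical cases we apply the proposition twice.

Let $y\in\Theta_m$, let $E\subset B_k(y)$ be standard, and let $Z$ count the visits of $\xi_1,\dots,\xi_{L_k}$ to $E$. Then $\mathbb EZ=L_k\mu(E)$. By Lemma 8(c) and (7), $\mathbb EZ^2\le CL_k\mu(E)$. Cauchy–Schwarz gives $h_k(E)\ge cL_k\mu(E)$. So $\Theta_m$ satisfies $(\mathrm H_\gamma)$ for some $\gamma>0$.

It follows that the Borel set $\{y\in\Theta_m:V(y,y)=\infty\}$ is not hit. Otherwise, Proposition 11 would give a measure on a compact subset of it, contradicting Proposition 10.

Hence some compact subset of $A\cap\Theta_m$ on which $V(y,y)$ is bounded is hit. For $E\subset B_k(y)$, Bonferroni's inequality gives
$$\frac{h_k(E)}{L_k}\ge\mu(E)-\sum_{1\le j<L_k}\mu\big(B_k(y)\cap T^{-j}B_k(y)\big).$$
So this compact set satisfies $(\mathrm H_1)$. Proposition 11 and (8) show that $A$ has positive capacity.

## 6. A set of positive capacity is hit

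We use the second moment method, which in this subject goes back to Billard [Bi]. Stage $k$ now means $[N_k,N_{k+1})$. In the independent cases, put $V=0$.

Let $A$ have positive capacity. By Lemma 9, (8), Proposition 10 and inner regularity, there are $m$, a compact set $A'\subset A\cap\Theta_m$ and a probability measure $\nu$ on $A'$ such that
$$\iint\exp\big(w(y,y')+V(y,y')+V(y',y)\big)\,d\nu\,d\nu<\infty. \tag{17}$$

Fix $k_0$ large. Let $U_l(y)$ be the event that $\xi_n\notin B_k(y)$ for all $k_0\le k\le l$ and all $n$ in stage $k$. We claim that, uniformly in $l$ and in $y,y'\in\Theta_m$, including $y=y'$,
$$\mathbb P\big(U_l(y)\cap U_l(y')\big)\asymp\exp\Big(-\sum_{k=k_0}^lb_k\,h_k\big(B_k(y)\cup B_k(y')\big)\Big). \tag{18}$$

Put $E_k=B_k(y)\cup B_k(y')$. By (7), $h_k(E_k)\le Ck^{-7}$ and $\sum_kb_kh_k(E_k)^2\le C$. This proves (18) in the independent cases.

In the dynamical cases, define $E_k^\pm$ by changing both radii to $\rho_k\pm\delta_k$. For a block or gap $J$ of stage $k$, let $\mathcal E_J^\pm$ be the event that $\xi_n^{(k)}\in E_k^\pm$ for some $n\in J$. The event that the orbit visits $E_k$ during $J$ lies between $\mathcal E_J^-$ and $\mathcal E_J^+$. By Lemma 8(b),
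$$\mathbb P(\mathcal E_J^+\setminus\mathcal E_J^-)\le C|J|\delta_k^\alpha.$$
So both products
$$\Pi^\pm=\prod_{\text{blocks }J}\big(1-\mathbb P(\mathcal E^\pm_J)\big)$$
are comparable to the right side of (18). By (Q), the left side is at most $2\Pi^-$.

For the lower bound, take $k_0$ so large that every block has $\mathbb P(\mathcal E_J^+)\le1/2$ and
$$\sum_{\text{gaps }J}\mathbb P(\mathcal E_J^+)\le C\sum_{k\ge k_0}\big(k^{-3/2}+M_k\delta_k^\alpha\big)\le\frac1{32}.$$
Let $\mathcal N$ be the event that $\mathcal E_J^+$ fails for every block $J$. By (Q), $\mathbb P(\mathcal N)\ge\Pi^+/2$. For a gap $J$, discard the conditions on its at most two adjacent blocks. Then (Q) gives
$$\mathbb P(\mathcal N\cap\mathcal E_J^+)\le8\,\Pi^+\,\mathbb P(\mathcal E_J^+).$$
Subtracting these terms shows that the left side of (18) is at least $\Pi^+/4$. This proves (18).

The quantity $h_k(B_k(y))+h_k(B_k(y'))-h_k(E_k)$ is the probability that one block visits both balls. Bound it by summing over the two visiting times. Since $b_kL_k\le M_k$, (18) yields
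$$\frac{\mathbb P(U_l(y)\cap U_l(y'))}{\mathbb P(U_l(y))\,\mathbb P(U_l(y'))}\le C\exp\big(w(y,y')+V(y,y')+V(y',y)\big).$$
By (17), the variables
$$Z_l=\int\frac{\mathbf 1_{U_l(y)}}{\mathbb P(U_l(y))}\,d\nu(y)$$
have mean $1$ and bounded second moments. So $\mathbb P(Z_l>0)\ge c$ for all $l$.

The random sets $\{y\in A':U_l(y)\text{ holds}\}$ are compact and decrease with $l$. Their intersection is therefore nonempty with probability at least $c$. It lies in $\mathcal F$, because $r_n\le\rho_k$ during stage $k$. Thus $A$ is hit, and Theorem 1 is proved. ∎

## 7. Proofs of the corollaries

**Corollary 2.** By (4),
$$\Phi(C|y-y'|)\le e^{W(y,y')}\le\Phi(c|y-y'|).$$
By Lemma 7 and $\tau\ge|y-y'|$, the finiteness of $\iint\Phi(b|y-y'|)\,d\nu\,d\nu$ does not depend on $b>0$. Theorem 1 gives the first assertion.

If $\int_0^1\Phi(t)t^{d-1}dt$ is finite, Haar measure has finite energy. If it is infinite, Lemma 7 shows that every probability measure has infinite energy. For $d=1$, the equivalence of this integral condition with (1) is due to Shepp [Sh]. For $v_n=\kappa/n$, we have $\log\Phi(t)=\kappa d\log(1/t)+O(1)$ as $t\to0$. ∎

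**Corollary 3.** (1) Normalise the potential $\phi$ to have pressure zero. Then $\alpha_+$ is the maximum of
$$\frac{\int(-\phi)\,d\eta}{\int\log|T'|\,d\eta}$$
over the invariant measures $\eta$ of the coding shift. So the Birkhoff sum of $\phi+\alpha_+\log|T'|$ over any periodic word is nonnegative. Every admissible word can be closed up by adding boundedly many symbols. The Gibbs property and bounded distortion therefore give $\mu(I)\ge c|I|^{\alpha_+}$ for all cylinders $I$.

For $y\in[0,1]$ and $r\le1$, the ball $B(y,r)$ contains a cylinder of length at least $cr$. Hence $\mu(B(y,r))\ge c_2r^{\alpha_+}$ for a constant $c_2>0$. Summing over those $n$ with $r_n\ge2|y-y'|$ gives
$$e^{W(y,y')}\ge c\,|y-y'|^{-s},\qquad s=c_2\,\alpha_+(\kappa/2)^{\alpha_+}.$$
So a measure of finite energy gives no mass to any set of Hausdorff dimension less than $s$. If $\kappa$ is large, then $s>1$ and there is no such measure.

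By Lemma 9, a measure of finite energy is carried by the points where $\mu$ has lower local dimension at least $\alpha_+(1-1/(2a))$. This holds for every integer $a\ge10$. Together with the lower bound for $\mu(B(y,r))$, it shows that the measure is carried by the points of local dimension exactly $\alpha_+$. If that set has dimension zero, no such measure exists for any $\kappa>0$.

(2) The invariant density $h$ is continuous on each partition interval. Also, as $t\to0$,
$$\sum_n(2\kappa/n-t)_+=2\kappa\log(1/t)+O(1).$$
Suppose $2\kappa\operatorname{ess\,inf}h\ge1$. Then $e^W\ge c/|y-y'|$ on each compact subinterval of $(0,1)$, and $W(0,0)=W(1,1)=\infty$. No nonzero measure on the line has finite energy for the kernel $1/|y-y'|$. So $[0,1]$ has zero capacity.

Otherwise, $2\kappa h\le s<1$ on some open interval. On a compact subinterval, $e^W\le C|y-y'|^{-s}$. Normalised Lebesgue measure on that subinterval has finite energy. ∎

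Conjugating the doubling map by a smooth circle diffeomorphism that fixes $0$ produces any prescribed smooth positive invariant density on the circle. So both outcomes occur for $\kappa=1$, the case asked about in [LS].

**Corollary 4.** Covering and the kernel $W$ are both monotone in $K$. For $\kappa>1$, choose an open polytope $K'$ with $K\subset K'\subset\kappa K$. For $\kappa<1$, choose one with $\kappa K\subset K'\subset K$. Apply case (I2) of Theorem 1 to $K'$. ∎

## References

[AHLZ] I. Aden-Ali, M. M. Høgsgaard, K. G. Larsen, N. Zhivotovskiy, *Majority-of-three: the simplest optimal learner?*, COLT 2024.

[AM] R. Anttila, M. Myllyoja, *Dvoretzky covering problem for general measures*, arXiv:2601.11470.

[BKT] B. Bárány, H. Koivusalo, S. Troscheit, *Dynamical covering sets in self-similar sets*, arXiv:2506.18447.

[Bi] P. Billard, *Séries de Fourier aléatoirement bornées, continues, uniformément convergentes*, Ann. Sci. École Norm. Sup. 82 (1965).

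[Bo] R. Bowen, *Equilibrium States and the Ergodic Theory of Anosov Diffeomorphisms*, Lecture Notes in Math. 470, Springer, 1975.

[Ca] R. Cairoli, *Une inégalité pour martingales à indices multiples et ses applications*, Séminaire de Probabilités IV, Springer, 1970.

[D] A. Dvoretzky, *On covering a circle by randomly placed arcs*, Proc. Nat. Acad. Sci. USA 42 (1956).

[FK] A.-H. Fan, D. Karagulyan, *On μ-Dvoretzky random covering of the circle*, Bernoulli 27 (2021).

[FST] A.-H. Fan, J. Schmeling, S. Troubetzkoy, *A multifractal mass transference principle for Gibbs measures with applications to dynamical Diophantine approximation*, Proc. London Math. Soc. 107 (2013).

[FS] P. J. Fitzsimmons, T. S. Salisbury, *Capacity and energy for multiparameter Markov processes*, Ann. Inst. H. Poincaré Probab. Statist. 25 (1989).

[HSSZ] M. Hauke, A. Shubin, E. Stefanescu, A. Zafeiropoulos, *Circle coverings driven by arithmetic sequences: a percolation approach to Diophantine approximation and fractal intersections*, arXiv:2604.02005.

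[Ka] J.-P. Kahane, *Recouvrements aléatoires et théorie du potentiel*, Colloq. Math. 60/61 (1990).

[Ke] A. S. Kechris, *Classical Descriptive Set Theory*, Springer, 1995.

[Kh] D. Khoshnevisan, *Multiparameter Processes*, Springer, 2002.

[LS] L. Liao, S. Seuret, *Diophantine approximation by orbits of expanding Markov maps*, Ergodic Theory Dynam. Systems 33 (2013).

[Ly] R. Lyons, *Random walks, capacity and percolation on trees*, Ann. Probab. 20 (1992).

[PP] R. Pemantle, Y. Peres, *Galton–Watson trees with the same mean have the same polar sets*, Ann. Probab. 23 (1995).

[Sh] L. A. Shepp, *Covering the circle with random arcs*, Israel J. Math. 11 (1972).

[Z] Y. Zhou, *The higher-dimensional Shepp problem: an exact criterion for random ball coverings of tori*, arXiv:2609.02156.
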